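\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{dfn}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\U{\mathcal U}
\newcommand\hdim{\dim_{\mathrm H}}
\newcommand\SL{\mathrm{SL}}

\title[Littlewood's problem at the critical logarithm]{Exact Hausdorff dimension in Littlewood's problem \\ at the critical logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $0\le c<0.2611\ldots$ the pairs $(\alpha,\beta)$ with $\liminf q\log q\,\|q\alpha\|\,\|q\beta\|=c$ form a set of Hausdorff dimension exactly $2-8\log(4/3)\,c/\zeta(3)$. The proof rests on a general principle for removing rectangles of many shapes at once.
\end{abstract}

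\maketitle

\section{Introduction}

Kleinbock \& Wang \cite{KW} gave a general criterion for a limsup set of rectangles to have full measure, in a setting with one shape of rectangle at each scale. The best known problem about such sets involves all shapes at once. Writing $\|\cdot\|$ for the distance to the nearest integer, the inequality $\|q\alpha\|\,\|q\beta\|<\psi(q)$ places $(\alpha,\beta)$ in one of about $\log q$ differently shaped rectangles around a rational point. Here the measure is known. By Gallagher \cite{Gal}, almost every pair satisfies $\liminf q(\log q)^2\|q\alpha\|\,\|q\beta\|=0$.

The difficulty lies in the complement of the limsup set. Littlewood's conjecture says that $\liminf q\|q\alpha\|\,\|q\beta\|=0$ without exception, and Einsiedler, Katok \& Lindenstrauss \cite{EKL} showed that the exceptions have Hausdorff dimension zero. The true universal rate is believed to carry exactly one logarithm.

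\begin{dfn}[Logarithmic Littlewood constant]
For $(\alpha,\beta)\in\R^2$ put
$$L(\alpha,\beta)=\liminf_{q\to\infty}\ q\log q\,\|q\alpha\|\,\|q\beta\|.$$
\end{dfn}

Peck \cite{Peck} proved that $L$ is finite when $1,\alpha,\beta$ is a basis of a real cubic field. Badziahin \& Velani \cite{BV} conjectured that the set of pairs with $\liminf q(\log q)^{a}\|q\alpha\|\,\|q\beta\|>0$ is empty for $a<1$ and has full dimension for $a\ge1$. Bugeaud \& Moshchevitin \cite{BM} obtained full dimension for $a=2$. The closest earlier result that we know of is the following.

\begin{thm}[Badziahin \cite{Bad}]
The set of pairs with
$$\liminf_{q\to\infty}\ q\log q\,\log\log q\,\|q\alpha\|\,\|q\beta\|>0$$
has Hausdorff dimension two.
\end{thm}

This does not produce a pair with $L>0$. A much finer question is how the dimension of $\{L\ge c\}$ depends on $c$. For a single badly approximable number the corresponding question was studied by Kurzweil \cite{Kur} and Hensley \cite{Hen}, and for linear forms by Broderick \& Kleinbock \cite{BK} and Simmons \cite{Sim}. In those cases the answers are estimates or asymptotic formulae as $c\to0$. We show that in Littlewood's problem the dimension is an explicit linear function of $c$ on a whole interval.

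\section{The Framework and Main Results}

\subsection{The Framework}
Let $G=\SL_2(\R)$ and $K=\mathrm{SO}(2)$. Vectors in $\R^2$ are written $v=(\xi,\eta)$, and $\xi,\eta$ also denote the coordinate functionals. Put
$$a_n(\xi,\eta)=(2^{n/2}\xi,2^{-n/2}\eta),\qquad u_t(\xi,\eta)=(\xi+t\eta,\eta).$$
Let $Y$ be the space of pairs $y=(\Lambda,\chi)$, where $\Lambda\subset\R^2$ is a unimodular lattice and $\chi:\Lambda\to\R/\Z$ is a homomorphism. Let $\mu$ be the probability measure under which $\Lambda$, and then $\chi$, is Haar distributed. It is preserved by the maps
$$g(\Lambda,\chi)=(g\Lambda,\chi\circ g^{-1}),\qquad \tau_\ell(\Lambda,\chi)=(\Lambda,\chi+\ell),$$
where $g\in G$ and $\ell$ is a linear form on $\R^2$. Note that $g\tau_\ell=\tau_{\ell\circ g^{-1}}g$. With Euclidean and operator norms, define
$$\U_n(R)=\{\tau_\ell g:\ |g|\le R,\ |\ell|\le R2^{-n/2}\},\qquad \U_n=\U_n(2).$$

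\begin{dfn}[Norm at scale $n$]
For any $h:Y\to[0,\infty)$, let $\|h\|_{(n)}$ be the infimum of $\|H\|_{L^2(\mu)}$ over Borel functions $H$ such that $h(\gamma y)\le H(y)$ for all $y\in Y$ and $\gamma\in\U_n$.
\end{dfn}

An {\em $n$-cell} is a half-open dyadic square $Q\subset[0,1)^2$ of side $2^{-n}$. If its lower left corner is $(\alpha,\beta)$, its {\em state} $y(Q)=(\Lambda,\chi)$ is given by
$$\Lambda=\{a_n(q\alpha-p,q):p,q\in\Z\},\qquad \chi\big(a_n(q\alpha-p,q)\big)=q\beta .$$
The $(n+j)$-cell $Q'$ with corner $(\alpha,\beta)+2^{-n}t$, where $t=(t_1,t_2)$, then has state
\begin{equation}\label{child}
y(Q')=a_j\sigma_n(t)\,y(Q),\qquad \sigma_n(t)=\tau_{2^{-n/2}t_2\eta}\,u_{t_1}.
\end{equation}
We write $Q^T$ for the reflection of $Q$ in the diagonal.

\begin{dfn}[Sieve]
A sieve is a sequence $W_0\ge W_1\ge\cdots$ of functions $[0,1)^2\to[0,1]$ with $W_n$ constant on $n$-cells. Its masses are $P_n=\int W_n$.
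\end{dfn}

\subsection{Main Results}
The general principle says that a sieve which loses mass more slowly than $2^{-n/2}$ cannot concentrate on rare states. The state of an $n$-cell records rectangles of about $n$ shapes, yet the constant does not depend on $n$.

\begin{thm}[General principle]\label{principle}
For every $0<\lambda<1/2$ there is $C_\lambda$ such that for every sieve, every $n$ and every $h:Y\to[0,\infty)$,
$$4^{-n}\sum_{n\text{-cells }Q}W_n(Q)\,h\big(y(Q)\big)\le C_\lambda\|h\|_{(n)}\,P_n^*,\qquad P_n^*=\max_{0\le j\le n}2^{-\lambda(n-j)}P_j .$$
By symmetry the same holds with $y(Q^T)$ in place of $y(Q)$.
\end{thm}

Our main result is the following application. Put
$$c_0=\frac{\zeta(3)}{16\log(4/3)}=0.2611\ldots$$

\begin{thm}[Dimension theory]\label{main}
For $0\le c<c_0$,
$$\hdim\{L=c\}=\hdim\{L\ge c\}=2-\frac{8\log(4/3)}{\zeta(3)}\,c .$$
\end{thm}

\begin{cor}
The set $\{L>0\}$ has Hausdorff dimension two, and $L$ takes every value in $[0,c_0)$.
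\end{cor}

The first assertion is the full dimension half of the conjecture of Badziahin \& Velani. The second is an analogue of Hall's ray in the Lagrange spectrum.

\begin{rem}\rm
The range $c<c_0$ is the range in which the dimension exceeds $3/2$, and it comes from the exponent $1/2$ in Theorem \ref{principle}. For $c\ge c_0$ we obtain only $\hdim\{L\ge c\}\le3/2$. We expect the formula to persist up to $c=4c_0$, where it vanishes, but we do not prove this.
\end{rem}

\begin{rem}\rm
The linear formula is the one predicted by Dvoretzky's random covering model \cite[Chapter 11]{Kah}. Comparing successive masses inductively goes back to Peres \& Schlag \cite{PS}. Exponential mixing was used for dimension estimates in \cite{BK}, and Theorem \ref{principle} is akin to spectral bounds for subsets of expander graphs \cite{Kahale}. Poisson laws for small products of linear forms were found by Dolgopyat \& Fayad \cite{DF} and Bj\"orklund \& Gorodnik \cite{BG}. We prove the version that we need directly.
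\end{rem}

\noindent{\bf The Organization of the Paper.}
Theorem \ref{principle} is proved in \S\ref{pf}. In \S\ref{poi} we show that the rectangles seen from a typical state form a Poisson process. The two are combined in \S\ref{lit} to prove Theorem \ref{main}.

\medskip

From now on $0<c<c_0$, since the case $c=0$ follows from Gallagher's theorem. The following notation is used throughout.
\begin{itemize}
\item $\kappa=4c\log(4/3)/\zeta(3)<1/4$ and $\theta=2^{-\kappa}$. The claimed dimension is $2-2\kappa$.
\item $\lambda,\lambda'$: fixed numbers with $2\kappa<\lambda<\lambda'<1/2$.
\item $E=(\R^2\smallsetminus\{0\})/\pm1$, with the Lebesgue measure of the upper half-plane.
\item $a\ll b$ or $a=O(b)$: $|a|\le Cb$ for a constant $C$. Subscripts indicate dependence.
\end{itemize}

\section{Proof of the General Principle}\label{pf}

We need one standard spectral estimate.

\begin{lem}\label{gap}
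Let $H\in L^2(\mu)$ be $K$-invariant, let $b\ge1$, and put $\Psi(y)=\int_KH(a_bky)\,dk$. Then
$$\Big\|\Psi-\int H\,d\mu\Big\|_2\ll b\,2^{-b/2}\|H\|_2 .$$
\end{lem}

\begin{proof}
Expand functions on $Y$ in Fourier series in $\chi$. The zero mode gives $L^2(G/\SL_2(\Z))$. Its mean zero part is tempered, because the modular surface has no eigenvalue in $(0,1/4)$ \cite[Chapter 11]{Iw}. Each $\SL_2(\Z)$-orbit of nonzero modes gives $L^2(G/\Gamma')$ with $\Gamma'$ cyclic, which is tempered because $\Gamma'$ is amenable. So the mean zero part of $L^2(\mu)$ is a tempered representation of $G$.

By \cite{CHH}, the matrix coefficients of $K$-invariant unit vectors in a tempered representation are bounded by the Harish-Chandra function, whose value at $a_b$ is $O(b2^{-b/2})$. Apply this to $H-\int H$ and $\Psi-\int H$.
\end{proof}

\noindent{\em Proof of Theorem \ref{principle}.}
Denote the left-hand side by $I_n(h)$. Let $b\ge1$ be an integer to be chosen, and put
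$$Th(y)=4^{-b}\sum_{t\in2^{-b}\Z^2\cap[0,1)^2}h\big(a_b\sigma_n(t)y\big).$$
Since $W_{n+b}\le W_n$, equation \eqref{child} gives $I_{n+b}(h)\le I_n(Th)$. All constants in Steps 1 and 2 are absolute.

\smallskip
{\em Step 1.} Fix $B>\|h\|_{(n+b)}$ and a large absolute constant $R$. The set $\U_{n+b}(R)$ is covered by $O(1)$ right translates of $\U_{n+b}$. At scale $0$ this is compactness, and rescaling $\ell$ is a group automorphism. Add the corresponding translates of a majorant of $h$ and average over $K$. This gives a $K$-invariant $H$ with $\|H\|_2\ll B$ and
$$h(\gamma y)\le H(y)\qquad\text{for all }y\in Y,\ \gamma\in\U_{n+b}(R).$$

\smallskip
{\em Step 2.} Let $\gamma=\tau_\ell g\in\U_n$. For $(x_1,x_2,x_3)\in[0,1)^3$, let $t$ be obtained by rounding $(x_1,x_2)$ down to $2^{-b}\Z^2$. We have $a_b\sigma_n(s)=\sigma_{n+b}(2^bs)a_b$ for $s\in\R^2$, and $a_b\tau_{s\xi}=\tau_{2^{-b/2}s\xi}\,a_b$ for $s\in\R$. Hence
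$$a_b\sigma_n(t)\gamma\in\U_{n+b}(O(1))\;a_b\tau_{\ell'}u_{x_1}g,\qquad \ell'=2^{-n/2}(x_3\xi+x_2\eta)+\ell\circ u_{-x_1}.$$
Write $u_{x_1}g=pk$, with $k\in K$ and $p$ lower triangular with positive diagonal. Both $p$ and $a_bpa_b^{-1}$ are bounded, and $\tau_{\ell'}p=p\tau_{\ell'\circ p}$. So if $R$ is large enough,
$$h\big(a_b\sigma_n(t)\gamma y\big)\le H\big(a_b\tau_{\ell'\circ p}\,ky\big).$$

Let $g_1,g_2$ be the rows of $g$. The first row of $k$ is the direction of $g_1+x_1g_2$. Thus $x_1\mapsto k$ is injective, with angular speed $|g_1+x_1g_2|^{-2}\ge1/16$. For fixed $x_1$, the map $(x_2,x_3)\mapsto2^{n/2}\ell'\circ p$ is affine, preserves area and has bounded image. Integrating over $(x_1,x_2,x_3)$, and using $\tau_{\ell''}k=k\tau_{\ell''\circ k}$, we obtain
$$Th(\gamma y)\le C\,\overline\Psi(y).$$
Here $\Psi$ is as in Lemma \ref{gap}, and $\overline\Psi(y)$ is the average of $\Psi(\tau_{\ell''}y)$ over a fixed centred disc of forms $\ell''$ of radius $O(2^{-n/2})$.

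Put $h'=\max\{0,Th-C\int H\}$. Then $h'(\gamma y)\le C|\overline\Psi(y)-\int H|$ for all $\gamma\in\U_n$. Averaging over the disc does not increase $L^2$ norms, so Lemma \ref{gap} gives
\begin{equation}\label{rec}
I_{n+b}(h)\le C_1BP_n+I_n(h'),\qquad \|h'\|_{(n)}\le C_1b2^{-b/2}B .
\end{equation}

\smallskip
{\em Step 3.} Choose $b$ with $C_1b2^{-b/2}\le2^{-\lambda b-1}$. For any $y$ we have $h(y)\,\mu(\U_n^{-1}y)^{1/2}\le\|h\|_{(n)}$, and $\mu(\U_n^{-1}y)>0$. Only finitely many cells have $n<b$, so the theorem holds for $n<b$ with some $C_\lambda\ge2^{\lambda b+1}C_1$.

Suppose that it holds for $n$. Since $P_n\le P_n^*\le2^{\lambda b}P^*_{n+b}$, \eqref{rec} gives
$$I_{n+b}(h)\le(2^{\lambda b}C_1+C_\lambda/2)BP_{n+b}^*\le C_\lambda BP^*_{n+b}.$$
Letting $B$ decrease to $\|h\|_{(n+b)}$ completes the induction.\hfill$\Box$

\section{A Poisson Model}\label{poi}

For $t\in\R/\Z$ and $v\in\R^2\smallsetminus\{0\}$ put
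$$D_n(t)=\min_{1\le k\le n}k^2\|kt\|,\qquad \omega_n(v)=\log(2^{n/2}|v|).$$
For $y=(\Lambda,\chi)$, let $\Pi_n(y)$ be the configuration in $E$ of the nonzero points
\begin{equation}\label{range}
\tilde v=\Big(\frac{D_n(\chi(v))\,\omega_n(v)}{c}\Big)^{1/2}v,\qquad \pm v\in\Lambda\text{ primitive},\quad e^{\sqrt n}\le|v|\le2^{n/6}e^{-\sqrt n}.
\end{equation}
In this range $\omega_n(v)$ is comparable to $n$. Off the axis $\eta=0$ we use the coordinates
$$x=\xi/\eta,\qquad r=\eta^{-2},$$
and think of a point as the interval with centre $-x$ and radius $r$. The measure on $E$ is $dx\,dr/(2r^2)$. The map $u_t$ adds $t$ to $x$, and $a_j$ multiplies $x$ and $r$ by $2^j$.

A {\em test function} is a compactly supported Lipschitz function $f:E\to[0,1]$. For a configuration $\Pi$ we write
$$\Phi_f(\Pi)=\prod_{w\in\Pi}\big(1-f(w)\big).$$

\begin{lem}\label{first}
Let $\delta>0$, $0<X<X'$ and $\mathcal K\subset\N$. The $\mu$-mean number of pairs $(v,k)$, with $v\in\Lambda$ primitive and $k\in\mathcal K$, such that
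$$X\le|v|\le X',\qquad k^2|v|^2\|k\chi(v)\|\le\delta$$
is $O\big(\delta\log(X'/X)\sum_{k\in\mathcal K}k^{-2}\big)$. The same holds with the condition $X\le k|v|\le X'$.
\end{lem}

\begin{proof}
Given $\Lambda$, the value $k\chi(v)$ is uniform, so the second condition has probability at most $2\delta k^{-2}|v|^{-2}$. Sum over $v$ by Siegel's mean value formula.
\end{proof}

\begin{lem}[Stability]\label{stab}
Fix $R\ge2$ and a test function $f$. For all $y$ outside a set of measure $O(n^{-1/2})$, all integers $0\le j\le R$ and all $\gamma=\tau_\ell g\in\U_n(R)$,
$$\Phi_f\big(\Pi_{n+j}(\gamma y)\big)=\Phi_f\big(g\Pi_n(y)\big)+O(n^{-1/2}).$$
The constants depend on $R$, $f$ and $c$.
\end{lem}

\begin{proof}
Both products are indexed by primitive $\pm v\in\Lambda$, with $\chi(v)$ replaced on the left by $\chi(v)+\ell(gv)$. Call $v$ relevant if it gives a factor different from $1$ on either side. Then $|v|$ lies in the range \eqref{range} enlarged by a bounded factor. So for $k\le n+R$, the replacement changes $k^2|v|^2\|k\chi(v)\|$ by
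$$O(k^3|v|^32^{-n/2})=O(n^3e^{-3\sqrt n}).$$
As $f$ has compact support, the integers $k$ attaining the minima on the two sides both satisfy $k^2|v|^2\|k\chi(v)\|\le R_1/n$, for a constant $R_1$.

Consider all pairs $(v,k)$ with this last property and $|v|$ in the enlarged range. By Lemma \ref{first}, outside a set of measure $O(n^{-1/2})$ there are at most $\sqrt n$ of them, none has $k>n$, and none has $|v|$ within a prescribed bounded factor of an endpoint in \eqref{range}.

For such $y$, every relevant $v$ occurs on both sides. Its two points have the same direction. Their squared lengths differ by $O(1/n)$, because $\omega_{n+j}(gv)=\omega_n(v)+O(1)$. So each of the at most $\sqrt n$ factors changes by $O(1/n)$.
\end{proof}

\begin{lem}[Poisson limit]\label{limit}
Under $\mu$, the configuration $\Pi_n$ converges in distribution to the Poisson process on $E$ with constant intensity $\kappa$.
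\end{lem}

\begin{proof}
By \cite[Theorem 4.11]{Kal} and dominated convergence, it suffices to fix $\Lambda$ and a test function $f$ and to show that
$$\mathbb E\,\Phi_f(\Pi_n)\to\exp\Big(-\kappa\int f\Big),$$
where $\mathbb E$ is the average over $\chi$. Constants may depend on $\Lambda$, $f$ and $c$. We regard $\chi$ as a point of a two-dimensional torus whose frequencies are the vectors of $\Lambda$. Put $f_v=f(\tilde v)$, a function of $\chi(v)$. For distinct primitive classes $\pm v$, the variables $\chi(v)$ are uniform and pairwise independent.

For $s<1/(2n^2)$, the set $\{D_n\le s\}$ is the disjoint union of the arcs of radius $s/k^3$ around the reduced fractions with denominator $k\le n$. Its measure is $2\varsigma_ns$, where $\varsigma_n=\sum_{k\le n}\varphi(k)k^{-3}\to\zeta(2)/\zeta(3)$. Therefore
$$\mathbb Ef_v=\frac{4c\,\varsigma_n}{|v|^2\omega_n(v)}\int_0^\infty f\big(\rho v/|v|\big)\rho\,d\rho .$$
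Primitive vectors are equidistributed with density $1/\zeta(2)$. The integral of $dX/(X\log(2^{n/2}X))$ over the range \eqref{range} tends to $\log(4/3)$. Hence
\begin{equ}\label{mean}
\sum_v\mathbb Ef_v\longrightarrow\kappa\int f .
\end{equ}

Put $s=\lfloor\sqrt n\rfloor$ and
$$X_i=\sum_{2^i\le|v|<2^{i+1}}f_v,\qquad U_i=\prod_{|v|<2^i}(1-f_v).$$
There are $O(n)$ nonzero $X_i$, and $\mathbb EX_i\ll1/n$. Pairwise independence gives
\begin{equation}\label{tel}
\mathbb EU_{i+1}=\mathbb EU_i-\mathbb E(U_{i-s}X_i)+O(s/n^2),\qquad \mathbb EU_{i-s}=\mathbb EU_i+O(s/n).
\end{equation}

We now bound the covariance of $U_{i-s}$ and $X_i$. The function $D_n$ is $n^3$-Lipschitz, so $|\nabla f_v|\ll n^4|v|^3$. This gradient vanishes outside an event $\{D_n(\chi(v))\ll n^{-1}|v|^{-2}\}$. By pairwise independence, the number of these events which occur has bounded second moment. Thus
$$\|\nabla U_{i-s}\|_2\ll n^42^{3(i-s)}.$$
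So the part of $U_{i-s}$ with frequencies of length above $2^{3i-s}$ has $L^2$ norm $O(n^42^{-2s})$.

The nonzero frequencies of $X_i$ are multiples of the vectors $v$ in its sum. There are $O(2^{4i-s})$ of length at most $2^{3i-s}$, each with coefficient $O(4^{-i}/n)$. That part of $X_i$ therefore has norm $O(2^{-s/2})$. Since $\|U_{i-s}\|_2\le1$ and $\|X_i\|_2\ll1$, the covariance is $O(2^{-s/2})$.

Now \eqref{tel} becomes $\mathbb EU_{i+1}=(1-\mathbb EX_i)\,\mathbb EU_i+O(s/n^2)$. Iterate this and use \eqref{mean}.
\end{proof}

For each integer $m\ge3$ fix a test function $f_m$ such that
\begin{equation}\label{profile}
\begin{aligned}
f_m&=1&&\text{on }\{2^m-1\le r\le2^{m+1}+1,\ |x|\le r+2\},\\
f_m&=0&&\text{off }\{2^m-2\le r\le2^{m+1}+2,\ |x|\le r+3\}.
\end{aligned}
\end{equation}
Then $\int f_m=\log2+O(2^{-m})$. We write $\Phi_m=\Phi_{f_m}$.

A {\em pattern} of length $M$ and level $m$ is a set $J\subset\{1,\dots,M\}$ containing $M$, together with integers $3\le m_j\le m$ for $j\in J$, such that
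\begin{itemize}
\item $m_M=m$, and $j-m_j$ is strictly increasing on $J$;
\item the second largest element $j'$ of $J$, if there is one, has $j'\ge M-2$ and $m_{j'}\ge m-1$.
\end{itemize}
For $t\in[0,1)$ write $t^{(j)}=2^{-j}\lfloor2^jt\rfloor$, and put
$$V_k(\Pi,t)=\prod_{j\in J,\ j\le k}\Phi_{m_j}\big(a_ju_{t^{(j)}}\Pi\big),\qquad \overline V_k(\Pi)=\int_0^1V_k(\Pi,t)\,dt,\qquad \varepsilon=2^{-\lambda'M}.$$

\begin{lem}[Concentration]\label{conc}
There is an absolute constant $A_1$ with the following property. Let $m$ exceed an absolute constant, let $M$ be large in terms of $m$ and $\lambda'$, and fix a pattern. Let $\Pi$ be Poisson of intensity $\kappa$. With probability at least $1-2^{-2M}$, every $g\in G$ with $|g|\le2$ satisfies
\begin{equation}\label{hazard}
\big|\overline V_M(g\Pi)-\theta\,\overline V_{M-1}(g\Pi)\big|<A_12^{-m}\,\overline V_{M-1}(g\Pi)+4\varepsilon .
\end{equation}
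\end{lem}

\begin{proof}
First take $g=1$. Put $T=(2^{m+1}+2)2^{-M}$. The factor $j=M$ involves only points with $r\le T$, and the factors $j<j'$ involve only points with $r>T$. So we can write
$$V_{M-1}=V'S,\qquad V_M=V'SS',$$
where $V'$ collects the contributions of the points with $r>T$, $S$ is the rest of the factor $j'$, and $S'$ is the factor $M$. If $J=\{M\}$, then $S=1$.

Both $S(t)$ and $S'(t)$ depend only on the points with $r\le T$ and $|x+t|\le2T$. For $S(t)$ one also needs $r\ge2^{m+1-M}(1-2^{2-m})$, which leaves a region of measure $O(2^{-m})$. Since $\mathbb ES'(t)=\exp(-\kappa\int f_m)$, we get
$$\mathbb ES(t)=1-O(2^{-m}),\qquad \mathbb E\big(S(t)S'(t)\big)=\theta+O(2^{-m}).$$

Condition on the points with $r>T$, and cut $[0,1)$ into intervals of length $4T$, the last possibly shorter. The contributions of the even numbered intervals to $\overline V_{M-1}$, or to $\overline V_M$, are independent. So are those of the odd numbered intervals. By Hoeffding's inequality, except with probability $8\exp(-\varepsilon^2/16T)$, both integrals are within $\varepsilon$ of their conditional means. These means are $(1-O(2^{-m}))\int V'$ and $(\theta+O(2^{-m}))\int V'$. This gives \eqref{hazard} for $g=1$, with $3\varepsilon$ in place of $4\varepsilon$.

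We have $\varepsilon^2/T\ge2^{(1-2\lambda')M-m-2}$, and $g\Pi$ has the same law as $\Pi$. So, except with probability $2^{-3M}$, the same estimate holds at every point of a $2^{-7M}$-net of size $2^{O(M)}$ in $\{|g|\le2\}$.

Only points $w$ with $|w|\ll_m2^{M/2}$ are involved. Except with probability $O_m(2^{-3M})$ there are at most $2^{4M}$ of them. In that case $g\mapsto\overline V_k(g\Pi)$ has Lipschitz constant $O_m(M2^{5M})$, and \eqref{hazard} follows for all $g$.
\end{proof}

We now transfer this to $Y$. For a pattern, a state $y$ and $t\in[0,1)^2$, with $t^{(j)}$ taken coordinatewise, put
$$\widetilde V_k(y,t)=\prod_{j\in J,\ j\le k}\Phi_{m_j}\Big(\Pi_{n+j}\big(a_j\sigma_n(t^{(j)})y\big)\Big).$$
Call $y$ {\em regular at scale $n$} if there are step functions $\phi_{M-1},\phi_M:[0,1)\to[0,1]$ with
\begin{equation}\label{regular}
\begin{gathered}
|\widetilde V_k(y,t)-\phi_k(t_1)|\le\varepsilon\quad\text{for all $t$ and $k=M-1,M$},\\
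\Big|\int\phi_M-\theta\int\phi_{M-1}\Big|\le A_12^{-m}\int\phi_{M-1}+4\varepsilon .
\end{gathered}
\end{equation}

\begin{cor}\label{irr}
Let $m,M$ be as in Lemma \ref{conc}, and let $n$ be large in terms of them. For every pattern, the indicator function $h$ of the irregular states satisfies $\|h\|_{(n)}\le2^{1-M}$.
\end{cor}

\begin{proof}
There are finitely many patterns, so fix one. The function $\overline V_k(g\Pi)$ is jointly continuous in $g$ and $\Pi$. Hence the configurations violating \eqref{hazard} for some $|g|\le2$ form a closed set.

By Lemmas \ref{stab}--\ref{conc}, there is a set of measure at most $2^{2-2M}$ outside which $\Pi_n(y)$ satisfies \eqref{hazard} for all $|g|\le2$, and
$$|\widetilde V_k(\gamma y,t)-V_k(g\Pi_n(y),t_1)|\le\varepsilon\qquad\text{for all $k$, $t$ and }\gamma=\tau_\ell g\in\U_n.$$
For such $y$ every point of $\U_ny$ is regular. Take $H$ to be the indicator function of the exceptional set.
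\end{proof}

\section{Littlewood's Problem}\label{lit}

\noindent{\em Proof of Theorem \ref{main}.}
By periodicity we work in the unit square.

\smallskip
{\em Step 1. The weights.}
Let $A$ be a large absolute constant, determined in Step 3. Choose $m_0$ large enough for Lemma \ref{conc}, and so that $\theta^2-A2^{-m_0}\ge2^{-\lambda}$. For each $m\ge m_0$, choose $M(m)$ large in terms of $m$. Then choose $n(m)\ge2^m$ large in terms of $m$ and $M(m)$, with $n(m+1)\ge n(m)+2$. The requirements on these numbers appear below and depend only on $m,c,\lambda,\lambda'$.

Let $m_n$ be the largest $m$ with $n(m)\le n$, or $m_0$ if there is none. Then $m_n\to\infty$, and $2^{m_n}\le n$ for $n\ge n(m_0)$.

Fix $N\ge n(m_0)$. Call $n$ {\em active} if $n>N$ and $m_n=m_{n-1}$. The inactive integers have density zero. Along the active integers, $n-m_n$ is strictly increasing and takes every large integer value. On an $n$-cell $Q$ define
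$$F_n=\Phi_{m_n}\big(\Pi_n(y(Q))\big)\;\Phi_{m_n}\big(\Pi_n(y(Q^T))\big)$$
if $n$ is active, and $F_n=1$ otherwise.

\smallskip
{\em Step 2. The remaining rectangles.}
The weights ignore a small proportion of the rectangles, which we now account for. Let $v\in\Lambda$ be primitive and $k\in\N$. Call $(v,k)$ {\em critical} for $y$ at stage $n$ if, with $m=m_n$,
\begin{equation}\label{critical}
k^2|v|^2\|k\chi(v)\|\le\frac{2^{m+8}}n,\qquad k|v|\ge\frac1n,\qquad (k|v|)^32^{-n/2}\le\frac{2^{m+8}}n .
\end{equation}
Call a critical pair {\em marginal} if $k>n$ or if $|v|$ is outside the range \eqref{range}. Let $h_n$ be the indicator function of the states which have a marginal pair.

Suppose that $h_n(\gamma y)=1$ for some $\gamma\in\U_n$. The last condition in \eqref{critical} controls the effect of $\gamma$ on $\chi$. So $y$ has a pair with
$$k^2|v|^2\|k\chi(v)\|\ll_m1/n,\qquad 1/(2n)\le k|v|\ll_m2^{n/6},$$
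and with $k>n$, or $k|v|\le2ne^{\sqrt n}$, or $k|v|\ge2^{n/6-1}e^{-\sqrt n}$. By Lemma \ref{first}, such $y$ have measure $O_m(n^{-1/2})$. Hence
\begin{equation}\label{marg}
\|h_n\|_{(n)}\ll_mn^{-1/4}.
\end{equation}
Let $B_n$ be the union of the $n$-cells $Q$ for which $y(Q)$ or $y(Q^T)$ has a marginal pair.

\smallskip
{\em Step 3. The mass of the sieve.}
Put
$$p_n=\prod_{j=1}^n(\theta^2-A2^{-m_j})=2^{-2\kappa n+o(n)}.$$
For $n>N$, let $Z_n$ be any union of $n$-cells of area at most $p_n/n$, and put $X_n=B_n\cup Z_n$. We also allow the choice $X_n=\emptyset$. Define $W_n=1$ for $n\le N$, and
$$W_n=W_{n-1}F_n(1-\mathbf 1_{X_n})\qquad(n>N).$$
We claim that for $n>N$,
\begin{equation}\label{ratio}
\Big|\frac{P_n}{P_{n-1}}-\theta_n\Big|\le A2^{-m_n},\qquad \theta_n=\begin{cases}\theta^2&\text{if $n$ is active},\\ 1&\text{otherwise}.\end{cases}
\end{equation}
In particular, $P_n=2^{-2\kappa n+o(n)}$.

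Assume \eqref{ratio} for the smaller indices. For $1\le j<n$ we then have $P_j\ge p_j$ and $P_j\ge2^{-\lambda}P_{j-1}$, so that $P_j^*=P_j$. Write $m=m_n$, $M=M(m)$ and $n'=n-M$.

For $N<j\le n$, apply Theorem \ref{principle} at stage $j$ to the sieve $W_0,\dots,W_{j-1},W_{j-1},\dots$ By \eqref{marg} and the bound on the area of $Z_j$,
\begin{equation}\label{loss}
\int_{X_j}W_{j-1}\ll_{m,\lambda}j^{-1/4}P_{j-1}.
\end{equation}
Since $n\ge n(m)$, this proves \eqref{ratio} when $n$ is inactive.

Now let $n$ be active, and put
$$I=\int W_{n'}F_{n'+1}\cdots F_{n-1},\qquad I'=\int W_{n'}F_{n'+1}\cdots F_n .$$
Summing \eqref{loss} over $\max\{n',N\}<j\le n$, and taking $n(m)$ large, gives
\begin{equation}\label{compare}
|I-P_{n-1}|+|I'-P_n|\le2^{-M}P_{n'} .
\end{equation}

The active integers $n'+j$ with $1\le j\le M$, together with the numbers $m_{n'+j}$, form a pattern of length $M$ and level $m$. Parametrise an $n'$-cell $Q$ by $t\in[0,1)^2$. By \eqref{child},
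$$F_{n'+1}\cdots F_{n'+k}=\widetilde V_k\big(y(Q),(t_1,t_2)\big)\,\widetilde V_k\big(y(Q^T),(t_2,t_1)\big).$$

Suppose that both states are regular at scale $n'$. By the first condition in \eqref{regular}, the average of this product over $Q$ is $\int\phi_k\int\phi_k'+O(\varepsilon)$ for $k=M-1,M$, where $\phi_k'$ belongs to $y(Q^T)$. By the second condition, the average for $k=M$ equals $\theta^2+O(2^{-m})$ times the average for $k=M-1$, up to an error $O(\varepsilon)$.

By Theorem \ref{principle} and Corollary \ref{irr}, the other cells carry $W_{n'}$-mass at most $4C_\lambda2^{-M}P_{n'}$. Thus, with an absolute constant,
$$|I'-\theta^2I|\ll2^{-m}I+(2^{-\lambda'M}+C_\lambda2^{-M})P_{n'} .$$
We have $P_{n'}\le2^{\lambda M}P_{n-1}$ and $\lambda<\lambda'$. So if $M(m)$ is large, this estimate and \eqref{compare} give \eqref{ratio} with an absolute constant $A$.

\smallskip
{\em Step 4. The upper bound.}
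Suppose that $F_n(\alpha,\beta)<1$ for some large $n$. After exchanging $\alpha$ and $\beta$ if necessary, the state of the $n$-cell containing $(\alpha,\beta)$ has a vector $v=(\xi,\eta)$, $\eta>0$, with $f_{m_n}(\tilde v)>0$. Let $(x,r)$ be the coordinates of $\tilde v$. Let $k\le n$ attain $D_n(\chi(v))$, and put $q=2^{n/2}k\eta\in\N$. By \eqref{profile},
$$\|q\alpha\|\le q2^{-n}(r+4),\qquad \|q\beta\|\le\|k\chi(v)\|+q2^{-n},\qquad k^2\eta^2\|k\chi(v)\|\,\omega_n(v)=\frac cr .$$
Also $2^{m_n}-2\le r\ll n$ and $\log q=\omega_n(v)+O(\log n)$. Therefore
$$q\log q\,\|q\alpha\|\,\|q\beta\|\le c\Big(1+\frac4r\Big)\frac{\log q}{\omega_n(v)}+(r+4)(k\eta)^32^{-n/2}\log q=c+o(1).$$

Hence, if $L(\alpha,\beta)>c$, then $F_n(\alpha,\beta)=1$ for all $n$, provided that $N$ is large enough. Fix $N$ and take every $X_n$ empty. The set on which all the $F_n$ equal $1$ is covered by at most $4^nP_n=2^{(2-2\kappa)n+o(n)}$ cells of side $2^{-n}$. Taking the union over $N$ gives $\hdim\{L>c\}\le2-2\kappa$. Applying this to constants increasing to $c$, we obtain
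\begin{equation}\label{upper}
\hdim\{L\ge c\}\le2-2\kappa .
\end{equation}

\smallskip
{\em Step 5. Surviving points.}
From now on $X_n=B_n\cup Z_n$. Every $P_n$ is positive, so by K\"onig's lemma there are nested $n$-cells $Q_n$ with $W_n(Q_n)>0$. Let $(\alpha,\beta)$ be the common point of their closures. We show that $L(\alpha,\beta)\ge c$ if $\alpha$ and $\beta$ are irrational.

Otherwise $q\log q\,\|q\alpha\|\,\|q\beta\|<c$ has infinitely many solutions. Let $p$ and $p'$ be the integers nearest to $q\alpha$ and $q\beta$. Dividing a solution by $\gcd(p,p',q)$ gives another solution, and each solution has only finitely many multiples which are solutions. So we may take $q$ arbitrarily large with $\gcd(p,p',q)=1$. By symmetry, assume that $\|q\alpha\|\le\|q\beta\|$. Put
$$\rho=\Big(\frac c{q^3\log q}\Big)^{1/2},\qquad \delta=\max\{\|q\beta\|,q\rho\}\le1,\qquad \rho_1=\frac{c}{\delta q^2\log q}.$$
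Then $|\alpha-p/q|<\rho_1\le\rho$. Choose the active $n$ with $2^m\le2^n\rho_1<2^{m+1}$, where $m=m_n$.

Let $k=\gcd(p,q)$, and let $v=(\xi,\eta)$ be the primitive vector of $y(Q_n)$ which corresponds to $(p/k,q/k)$. Then $k\eta=2^{-n/2}q$, and
\begin{equation}\label{data}
|\xi/\eta|\le2^n\rho_1+1,\qquad \big|\,\|k\chi(v)\|-\|q\beta\|\,\big|\le q2^{-n}\le\delta,\qquad k^2\eta^2\delta\log q=\frac c{2^n\rho_1}.
\end{equation}

In particular, $\eta\le|v|\le2^{m+2}\eta$. From $\rho_1\le\rho$ we get $q^3\log q\le2^{2n-2m}$, and so $\log q\le n$. The last relation in \eqref{data} then gives $k\eta\ge1/n$, whence $\log q\ge n/4$. These bounds and \eqref{data} imply \eqref{critical}.

So $(v,k)$ is critical. It is not marginal, because $W_n(Q_n)>0$. Thus $k\le n$ and $|v|$ lies in the range \eqref{range}, which has three consequences.
\begin{itemize}
\item $\delta=\|q\beta\|$. Otherwise $\rho_1=\rho$, and then $(k\eta)^3\gg_{m,c}2^{n/2}/n$, which is too large.
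\item $k^2\eta^2\cdot q2^{-n}\log q\le n^4e^{-3\sqrt n}$.
\item $D_n(\chi(v))=k^2\|k\chi(v)\|$, because $\chi(v)$ is within $O_m(e^{-2\sqrt n})$ of the reduced fraction $p'/k$.
\end{itemize}

Moreover, $\omega_n(v)=\log q+O(\log n)$. Since $n\ge n(m)$, it follows from \eqref{data} that the coordinates of $\tilde v$ satisfy $|r-2^n\rho_1|\le1$ and $|x|\le r+2$. By \eqref{profile}, $f_m(\tilde v)=1$. Then $F_n=0$ on $Q_n$, a contradiction.

\smallskip
{\em Step 6. The lower bound.}
Let $\mathcal E_1,\mathcal E_2,\dots\subset[0,1]^2$ be sets with $\hdim\mathcal E_i<s_i<2-2\kappa$. The numbers
$$b_i=\inf_{n\ge1}\ n^{-1}p_n2^{(2-s_i)n}$$
are positive. Since $\mathcal E_i$ has zero $s_i$-dimensional Hausdorff measure, there is a family of cells, all of side less than $2^{-N}$, such that
\begin{itemize}
\item the sum of the $s_i$-th powers of their sides is at most $2^{-i}b_i$;
\item for every $z\in\mathcal E_i$ there is an $n$ for which the family contains every $n$-cell whose closure contains $z$.
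\end{itemize}
Let $Z_n$ be the union of the $n$-cells in all these families. Its area is at most
$$\sum_i2^{-i}b_i2^{-(2-s_i)n}\le p_n/n,$$
so it is allowed in Step 3. The point constructed in Step 5 then lies in none of the $\mathcal E_i$.

Suppose that $\hdim\{L=c\}<2-2\kappa$. Take as the $\mathcal E_i$ the intersections with $[0,1]^2$ of the following sets: $\{L=c\}$, the set of pairs with a rational coordinate, and the sets $\{L\ge c'\}$ for rational $c'\in(c,c_0)$. The second has dimension $1$, and the last ones have dimension less than $2-2\kappa$ by \eqref{upper}.

The resulting point has irrational coordinates, and satisfies neither $L=c$ nor $L>c$. This contradicts Step 5. Hence $\hdim\{L=c\}\ge2-2\kappa$, which together with \eqref{upper} proves the theorem.\hfill$\Box$

\end{document}
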